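# Links of terminal quotient singularities have no Liouville fillings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Zhou's conjecture that the contact link of an isolated terminal quotient singularity $\mathbb C^n/G$ has no Liouville filling. Following Abouzaid, we use a whole moduli space of holomorphic curves as a null-bordism carrying extra structure. This excludes all strong fillings with torsion first Chern class when $G$ is cyclic or the quaternion group $Q_8$. An argument with the equivariant pants product at large primes reduces the conjecture to these cases.

## 1. Introduction

Let $G\subset U(n)$ be a finite group acting freely on the unit sphere. Let $Y=S^{2n-1}/G$, with its standard contact structure. Write the eigenvalues of $g\in G$ as $e^{2\pi i\theta_j}$ with $0<\theta_j\le 1$, and put
$$\operatorname{age}(g)=\theta_1+\dots+\theta_n .$$
With this convention $\operatorname{age}(1)=n$, and $\operatorname{age}(g)+\operatorname{age}(g^{-1})=n$ for $g\ne1$. By the Reid–Tai criterion, $\mathbb C^n/G$ is *terminal* exactly when $\operatorname{age}(g)>1$ for all $g\neq 1$. For $G\ne1$ this forces $n\ge3$.

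**Previous results.** Resolving the singularity gives a strong symplectic filling of $Y$. Eliashberg conjectured that $\mathbb{RP}^{2n-1}$ has no Liouville (exact) filling for $n\ge3$. This was proved by Zhou for $n\neq 2^k$ [Z1], by Ghiggini and Niederkrüger for odd $n$ [GN], and then by Zhou for all $n\geq 3$ [Z2].

Zhou conjectured the same for every isolated terminal quotient singularity [Z1, Z2]. The best results I know are those of [Z2]. They cover $n=3$, odd $n$ when $G$ has an even number of conjugacy classes, and further families of cyclic actions and of diagonal actions of subgroups of $SU(2)$. To my knowledge the conjecture was open even for cyclic groups. For earlier results on Calabi–Yau fillings of real projective spaces, see [Z1, Remark 3.6] and [AM].

**New results.** We prove the conjecture in full.

**Theorem A.** *If $G\ne1$ and $\mathbb C^n/G$ is an isolated terminal singularity, then $Y$ has no Liouville filling. It also has no symplectically aspherical strong filling.*

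This follows from two independent theorems. The first needs no exactness. It is a symplectic analogue of the non-existence of crepant resolutions.

**Theorem B.** *Let $n\ge3$. Let $G\neq1$ be cyclic or $Q_8$, with no element of age exactly $1$. Then $Y$ is not a boundary component of any compact symplectic manifold with convex boundary and torsion first Chern class.*

Call a finite group *rational* if any two generators of the same cyclic subgroup are conjugate.

**Theorem C.** *If $G\neq 1$, $\mathbb C^n/G$ is terminal, and $W$ is a Liouville filling of $Y$, then $H^2(W;\mathbb Q)=0$ and $G$ is rational.*

The only nontrivial rational groups that occur are $\mathbb Z/2$ and $Q_8$ (§5).

**Method and credit.** Abouzaid [A] obstructs Lagrangian embeddings by keeping an entire moduli space instead of counting its points. Explicit solutions form its boundary. A structure on the boundary, in his case a framing, extends over the moduli space, and this contradicts a bordism computation.

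Theorem B uses the same idea. The explicit solutions are affine lines far from the filling, as in the Eliashberg–Floer–McDuff theorem [M]. The structure is a cyclic covering, which extends by rotating the domain. The bordism obstruction is the nonzero class $[Y]\in H_{2n-1}(BG)$.

Theorem C uses Zhou's filtration by rational Conley–Zehnder indices [Z2] and the equivariant pants product of Seidel [S] and Shelukhin–Zhao [ShZ]. The cohomology of $W$ has a basis indexed by conjugacy classes. Computed near infinity, the $\ell$-th power operation sends the class of $g$ to that of $g^\ell$. Computed inside $W$, its leading term is a scalar.

We use standard transversality, compactness and gluing, and no virtual techniques. We quote two results of [Z2], both for terminal $\mathbb C^n/G$.

* **(Za)** For a Liouville filling $W$, $\dim H^*(W;\mathbb Q)=|\operatorname{Conj}G|$, the number of conjugacy classes.
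* **(Zb)** For a strong filling $W$, the map $\pi_1Y\to\pi_1W$ is onto.

Fact (Zb) is needed only for the second sentence of Theorem A.

## 2. The bounding construction: proof of Theorem B

Suppose $W$ has convex boundary, $Y$ is a component of $\partial W$, and $c_1(W)$ is torsion. Let $\widehat W$ be the completion. After enlarging $W$ and rescaling, the end over $Y$ is $E=\{|z|\ge1\}/G$, with the standard Liouville form $\lambda$. Choose a compatible $J$ that is standard on $E$, cylindrical on the other ends, and generic inside $W$.

Since $H^1(Y;\mathbb Z)=0$, some power of the flat section $\partial_1\wedge\dots\wedge\partial_n$ on $E$ extends to a trivialization of that power of $\det T\widehat W$.

Split $\mathbb C^n=L\oplus L^\perp$ invariantly, and write $z=(z',z'')$.

* If $G$ is cyclic, let $L=\mathbb Ce_1$ be an eigenline, and put $\mathcal A=\{e_1\}$.
* If $G=Q_8$, let $L=\mathbb C^2$, with the action generated by $\operatorname{diag}(i,-i)$ and $(z_1,z_2)\mapsto(-z_2,z_1)$. Let $\mathcal A\ni e_1$ contain one nonzero vector from each eigenline in $L$ of each element of order $4$.

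Let $C$ be the stabilizer of $\mathbb Ce_1$. It is $G$ in the first case and $\mathbb Z/4$ in the second. Its action on $e_1$ identifies it with a group of roots of unity. Put $U=\{|z''|>1\}/G\subset E$. The map $\pi_1U\to G$ is onto.

### 2.1 Planes

Let $a\in\mathcal A$ and $0<\theta\le1$, and suppose $ga=e^{2\pi i\theta}a$ for some $g\in G$, necessarily unique. Let $\mathcal P(a,\theta)$ be the space of $J$-holomorphic maps $u:\mathbb C\to\widehat W$ that lie in $E$ near $\infty$ and there have a multivalued lift
$$\tilde u(\zeta)=\zeta^\theta a+O(1).$$
The monodromy of this lift is $g$. Call $u$ *short* if $\theta<1$, and put $\mathcal P=\mathcal P(e_1,1)$. By the maximum principle, these planes do not enter the other ends, and nonconstant holomorphic spheres lie in the interior of $W$.

Extend the functions $\log^+|z|$ and $\log^+|z''|$ by zero outside $E$. Both are subharmonic along holomorphic curves. Along any of our planes the second is bounded, hence constant. So a plane that meets $U$ stays in $U$ and lifts to $\mathbb C^n$. This gives:

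> **(2.1)** No short plane meets $U$. The elements of $\mathcal P$ that meet $U$ are exactly the lines $\zeta\mapsto[\zeta e_1+w]$ with $|w''|>1$.

**Lemma 2.1.** *For generic $J$ the following hold.*

1. *The simple planes in $\mathcal P(a,\theta)$ form an oriented manifold of dimension $2\operatorname{age}(g)$. A non-simple element of $\mathcal P$ covers a short plane.*
2. *The union $Z$ of all short planes and nonconstant spheres is covered by smooth images of countably many manifolds of dimension at most $2n-4$.*
3. *The simple planes in $\mathcal P$ that meet a nonconstant sphere form the smooth image of a manifold of dimension $2n-2$.*

*Proof.* Let $f_j$ be an eigenbasis of $g$. Near $\infty$ write
$$\tilde u=\zeta^\theta a+\sum_j\xi_j(1/\zeta)\,\zeta^{\theta_j-1}f_j .$$
Allowing $\xi_j\in W^{1,p}$ defines a Banach manifold of maps, and near $\infty$ the equation is $\bar\partial\xi_j=0$. The frames $\zeta^{\theta_j-1}f_j$ extend $u^*T\widehat W$ over $\mathbb{CP}^1$. The linearization is an ordinary Cauchy–Riemann operator on this extension.

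Comparison with the flat section shows that the extension has degree $\operatorname{age}(g)-n$. So the index is $2\operatorname{age}(g)$, and $\operatorname{age}(g)$ is an integer whenever the space is nonempty.

Simple planes that meet the interior of $W$ are regular for generic $J$, and they carry the usual orientation [MS, Ch. 3]. The remaining planes are affine lines. Their linearization is the standard operator on the trivial bundle, so they are regular and carry the complex orientation.

Compactify $E$ using a resolution of $\mathbb{CP}^n/G$. Each plane then extends to a sphere, which factors through a simple one [MS, Prop. 2.5.1]. Only $\infty$ maps to the added divisor. So we can write $u=v\circ p$, with $v$ simple and $p$ a monic polynomial of some degree $d$. Then $v\in\mathcal P(a,\theta/d)$. This proves (1).

For a short plane, $\operatorname{age}(g^{-1})=n-\operatorname{age}(g)$ is a positive integer other than $1$. Hence $2\operatorname{age}(g)\le2n-4$. The space $\mathcal P(a,\theta)$ is invariant under translations of the domain, so evaluation at $0$ covers the images of its elements. Since $c_1$ is torsion, simple spheres with one marked point form a manifold of dimension $2n-4$. This proves (2).

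Finally, consider a simple plane in $\mathcal P$ and a simple sphere, each with a marked point, meeting at those points. These configurations form a manifold of dimension $(2n+2)+(2n-4)-2n$, by transversality of evaluation maps [MS, Ch. 6]. This proves (3). ∎

Extend the Liouville forms on the ends to a one-form $\bar\lambda$ on $\widehat W$, and put $e(u)=\int u^*(\omega-d\bar\lambda)$. This is locally constant on $\mathcal P$ and vanishes on the lines in (2.1). Let $W_R=W\cup(\{1\le|z|\le R\}/G)$. Replace $\lambda$ by $R^2\lambda/|z|^2$ on $|z|\ge R$ and apply Stokes' theorem. For $u\in\mathcal P$ this gives
$$\int_{u^{-1}(W_R)}u^*\omega\le\pi R^2+e(u).\tag{2.2}$$
The same argument bounds the Hofer energy.

### 2.2 Compactness

**Lemma 2.2.** *Let $u_\nu\in\mathcal P$ satisfy $e(u_\nu)\le0$ and $u_\nu(0)\to x\notin Z$. Then a subsequence converges, modulo sphere bubbling, to a simple $u\in\mathcal P$ with $u(0)=x$. The lifts converge uniformly near $\infty$. If there is no bubbling, then $e(u)=e(u_\nu)$ for large $\nu$. Otherwise $e(u)<0$ and $u$ meets a nonconstant sphere.*

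*Proof.* Fix $R>1$ with $x\in W_{R'}$ for some $R'<R$. Let $r_\nu$ be the radius at which $\max_{|\zeta|\le r_\nu}\log^+|u_\nu|=\log R$, and put $v_\nu(\zeta)=u_\nu(r_\nu\zeta)$.

The maximum of $\log^+|v_\nu|$ on the circle $|\zeta|=\rho$ is convex in $\log\rho$, with asymptotic slope $1$. Hence
$$\log^+|v_\nu(\zeta)|\le\log (R|\zeta|)\qquad(|\zeta|\ge1).$$
By (2.2) and Gromov compactness, a subsequence converges to a plane $v$, modulo finitely many bubbles in $W$.

Since $x\notin Z$, there is no bubble at $0$, and $v(0)=x$. Also $|v|=R$ somewhere on the unit circle. So $\log^+|v|$ is a nonconstant subharmonic function, and it is therefore unbounded. As $v$ has finite Hofer energy, it is proper [BEHWZ].

Let $g$ be the monodromy of $v$ at infinity. The growth bound gives
$$\tilde v=\sum_j c_j\zeta^{\theta_j}f_j+O(1),$$
with the $c_j$ not all zero. The function $\log^+|v''|$ is constant, being a limit of constants. So the displayed sum takes values in $L$.

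*Step 1: $g=1$.* Suppose $g\ne1$. We show that $v$ is a reparametrized short plane, which contradicts $x\notin Z$. For cyclic $G$ this is immediate.

For $Q_8$, let $q=z_1z_2$ and $\Phi=q^2$. The function $\Phi$ is invariant, and $|\Phi|\le\frac14$ on the unit sphere. Extend it continuously outside $E$ with the same bound.

We claim that $\Phi\circ v=O(\zeta)$. If not, fix a large circle on which $|\Phi\circ v|>1$ and $\Phi\circ v$ winds at least twice around $0$. The same holds for $v_\nu$ when $\nu$ is large. The monodromy of $v_\nu$ is nontrivial on this circle and trivial at infinity, so $v_\nu$ meets $W$ outside the circle. Hence $\Phi\circ v_\nu$ takes some value $y$ with $|y|=1$ outside the circle.

On each component of $v_\nu^{-1}(\operatorname{int}E)$, the function $\Phi\circ v_\nu$ is holomorphic, with boundary values of modulus at most $\frac14$. So all solutions of $\Phi\circ v_\nu=y$ are isolated and count positively. With multiplicity there are at least two inside the circle and at least one outside. But $\Phi\circ v_\nu=O(\zeta^2)$ allows at most two in total. This proves the claim.

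If $g=-1$, then $\tilde v=\zeta^{1/2}a+O(1)$. The claim gives $q(a)=0$, so $a$ lies on a coordinate axis.

If $g$ has order $4$, then $\tilde v=\zeta^{1/4}a+\zeta^{3/4}b+O(1)$, with $a$ and $b$ in the two different eigenlines of $g|_L$. The claim gives $q(b)=0$ and $q(a,b)=0$, where $q(\cdot,\cdot)$ is the polarization. If $b\ne0$, these force $a\in\mathbb Cb$, so $a=0$.

In each case $v$ is short up to reparametrization. Hence $g=1$.

*Step 2: convergence near infinity.* Let $\Omega=d\big(\chi(|z|)\lambda/|z|^2\big)$, where $\chi=0$ below $1$, $\chi=1$ above $2$, and $\chi'>0$ in between. This form is nonnegative on complex lines and positive on $1<|z|<2$. Since $g=1$,
$$\int v^*\Omega=\pi=\int v_\nu^*\Omega .$$
So if $\rho$ is large and then $\nu$ is large, $v_\nu$ has arbitrarily small $\Omega$-area on $|\zeta|\ge\rho$. Moreover $|v_\nu|>2$ on $|\zeta|=\rho$. By the monotonicity lemma, $v_\nu$ does not meet $\{|z|=3/2\}$ on $|\zeta|\ge\rho$.

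Thus the $v_\nu$ lift on this fixed region, and their Laurent series converge. The leading coefficients have norm $r_\nu$, so $r_\nu\to r>0$. Put $u(\zeta)=v(\zeta/r)$. Then $u\in\mathcal P$, and $u$ is simple because $x\notin Z$. Finally, $e(u)$ equals $\lim e(u_\nu)$ minus the area of the bubbles. ∎

### 2.3 The null-bordism

Let $\operatorname{Ver}:G\to C$ be the transfer homomorphism.

**Proposition 2.3.** *If $\gamma\in G=\pi_1Y$ maps to zero in $H_1(W,\partial W\setminus Y;\mathbb Z)$, then $\operatorname{Ver}(\gamma)=1$.*

*Proof.* Choose a map $\sigma:\Sigma\to\widehat W$ from a compact oriented surface. One boundary circle is a loop in $U$ representing $\gamma$, and the others lie in the other ends, outside $W$. Perturb $\sigma$ relative to its boundary so that it misses $Z$ and is transverse to evaluation at $0$ on the manifolds of Lemma 2.1(1) and (3). Then
$$N=\{(s,u)\in\Sigma\times\mathcal P:\ u(0)=\sigma(s),\ e(u)=0\}$$
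is an oriented surface. Its boundary consists of the lines (2.1) through the chosen loop.

An element $c\in C$ with $ce_1=\eta e_1$ acts on $\mathcal P$ by $u(\zeta)\mapsto u(\eta\zeta)$. The new normalized lift is $c^{-1}\tilde u(\eta\zeta)$. This action preserves orientations and is free on simple planes. So $N\to N/C$ is a principal $C$-bundle.

On lines the action is $w\mapsto c^{-1}w$. Hence $\partial N/C$ is the preimage of our loop in $\{|z''|>1\}/C$. By the cycle formula for the transfer, the product of the holonomies around its components is $\operatorname{Ver}(\gamma)^{\pm1}$.

It remains to show that the bundle is trivial outside a compact set. By unique continuation, a plane is determined by its Laurent coefficients at $\infty$. Let $\overline N$ be the resulting closure of $N$ in $\Sigma\times(\mathbb C^n)^{\mathbb N}$, with the product topology. Lemma 2.2 shows the following.

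* $\overline N$ is compact and metrizable, and $C$ acts freely on it.
* $K=\overline N\setminus N$ is closed, and $N$ inherits its manifold topology.
* Each point of $K$ is a pair $(s,u)$ with $u(0)=\sigma(s)$, where $u$ is simple and meets a nonconstant sphere.

By Lemma 2.1(3) and transversality, $K$ is countable. So the compact set $K/C$ is covered by finitely many disjoint open sets over which $\overline N\to\overline N/C$ is trivial. Their complement is a compact subset of $N/C$.

Choose a compact subsurface of $N/C$ containing a neighbourhood of this subset and of $\partial N/C$. Its new boundary circles have trivial holonomy. Since $C$ is abelian, the product of all its boundary holonomies is trivial. Hence $\operatorname{Ver}(\gamma)=1$. ∎

*Proof of Theorem B.* If $G$ is cyclic, then $\operatorname{Ver}$ is the identity, so $G$ injects into $H_1(W,\partial W\setminus Y)$. A faithful character $G\to\mathbb Q/\mathbb Z$ therefore extends to this group, with finite image $\mathbb Z/m$. We obtain a map $W\to B\mathbb Z/m$ that is null-homotopic on the other boundary components. So $[Y]$ maps to zero in $H_{2n-1}(B\mathbb Z/m)$.

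But $[Y]$ generates $H_{2n-1}(BG)\cong G$, and an inclusion of finite cyclic groups is injective on odd-degree homology. This is a contradiction.

If $G=Q_8$, then $\operatorname{Ver}(g)=1$ for $g\in C$, and $\operatorname{Ver}(g)=g^2=-1$ otherwise. So the character of $G$ with kernel $C$ extends to a homomorphism $H_1(W)\to\mathbb Q/\mathbb Z$. The associated finite cover of $W$ has torsion $c_1$ and has $S^{2n-1}/C$ as a boundary component. This contradicts the cyclic case. ∎

## 3. Floer complexes of a Liouville filling

In §§3–4, $\mathbb C^n/G$ is terminal and $W$ is a Liouville filling of $Y$. Put $a_0=\min_g\operatorname{age}(g)>1$. Fix a prime
$$\ell>\max\{|G|,\ 2n+1,\ n/(a_0-1)\}$$
such that $H^*(W;\mathbb Z)$ has no $\ell$-torsion. Put
$$k=\mathbb F_\ell,\qquad\Gamma=\mathbb Z/\ell,\qquad V=H^*(W,\partial W;k),\qquad D=(2n+2)\ell,$$
and fix an odd integer $M>D$.

### 3.1 Set-up

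Rescale the completion to a manifold $\widehat W_\varepsilon$ with end $\{|z|\ge\varepsilon\}/G$ and core $W_\varepsilon$. Call $(\mathbb C^n\setminus0)/G$ the *cone* and $\{1<|z|<2\}/G$ the *shell*. We use Hamiltonians $H=H^0+\kappa f$ of the following form.

* $H^0\geq0$ vanishes on the region enclosed by the shell. Beyond the shell it equals $T\pi|z|^2-\text{const}$, with the *slope* $T$ irrational. On the shell it is a small, compactly supported, $1$-periodic perturbation of a strictly convex function of $|z|^2$. Its nonconstant orbits of periods $1$ and $\ell$ are nondegenerate.
* $f\ge0$ is a Morse function equal to $|z|^2$ on the end. Its critical values are an increasing affine function of the Morse index. Near critical points of equal index it is the same quadratic function in Darboux charts, and $J$ is standard in these charts.

Almost complex structures are standard on the end outside the shell. We first choose $T$ and generic data in the shell, then $\varepsilon$ small, then $\kappa$ small. Finally we perturb the data slightly to achieve regularity on $\widehat W_\varepsilon$.

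**The complex $A$.** Let $A=CF(H;k)$, with the differential that *increases* the action $\int x^*\lambda-\int H\,dt$. It is dual to the complex used to define symplectic cohomology $SH^*(W)$. It is $\mathbb Z/2$-graded by the Lefschetz sign.

Nonconstant orbits have positive action and span a subcomplex $A_+$. The quotient $A_0$ is the Morse complex computing $V$ ([AS, Lemma 7.2], [SaZ]). In it, a critical point of index $i$ has degree $2n-i$. Let
$$\delta:V\to H(A_+)$$
be the connecting map.

A nonconstant orbit has a rational *degree* $|x|=\mu_{CZ}(x)+n$, computed with the flat trivialization of a power of the determinant on the cone. We do not yet know that this trivialization extends over $W$.

**The complex $B$.** Let $\Gamma$ act freely and linearly on $S^M$, and choose an invariant Morse–Smale pair. Let $B$ be the family Floer complex [Hu] over $S^M$ for $\ell$-periodic orbits of $H$. Its generators are $p\otimes x$, where $p$ is a critical point on $S^M$, and they have degree $\operatorname{ind}p+|x|$. The differential counts gradient lines coupled to Floer cylinders.

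Choose the almost complex structures to be invariant under the simultaneous action of $\Gamma$ on $S^M$ and on $\mathbb R/\ell\mathbb Z$. On $W_\varepsilon$, take them independent of both variables. Then $\Gamma$ acts on $B$ and on its nonconstant subcomplex $B_+$, and
$$B_0=B/B_+=C^*(S^M)\otimes A_0,$$
with trivial action on $A_0$. Restriction to one minimum on $S^M$ is a non-equivariant chain map $B\to CF(H^{(\ell)})$, where $H^{(\ell)}_t=\ell H_{\ell t}$. The Hamiltonian $H^{(\ell)}$ has slope $\ell T$, and the results below about $A$ apply to its Floer complex too.

**The product.** Let $S=\mathbb C\setminus\{\zeta^\ell=1\}$. The map $\zeta\mapsto\zeta^\ell-1$ makes it a branched $\Gamma$-cover of the cylinder. It has $\ell$ inputs and one output, at $\infty$. Pull back Floer's equation to $S$, couple it to half gradient lines in $S^M$, and count rigid solutions. This gives a $\Gamma$-equivariant chain map
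$$P:A^{\otimes\ell}\to B .$$
It is the product of [S, ShZ] before passing to invariants.

For transversality we add a small equivariant Hamiltonian term over a compact part of $S$, supported in the shell and in $W_\varepsilon$. Up to an arbitrarily small error, $P$ does not decrease action. So $P$ sends every tensor with a nonconstant factor into $B_+$, and it induces a map $A_0^{\otimes\ell}\to B_0$.

### 3.2 The degree filtration

Consider the equations defining the two differentials, the product, or a monotone continuation map, with all asymptotic orbits nonconstant. Define
$$\Delta=|\text{output}|-\sum|\text{inputs}|,$$
subtracting a further $1$ for a differential. For solutions in the cone, $\Delta$ is the dimension of the moduli space.

**Lemma 3.1.** *For small $\varepsilon$ and $\kappa$, every such solution has $\Delta\ge0$. Solutions with $\Delta<2(a_0-1)$ avoid $W_\varepsilon$. The counts with $\Delta=0$ equal the corresponding counts in the cone.*

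*Proof.* Shrinking $\varepsilon$ is neck-stretching along $Y$. There are finitely many choices of asymptotics. Fix one, take solutions with $\varepsilon,\kappa\to0$, and apply Floer and SFT compactness as in [BO, §5] and [CO, §9.5].

The inputs have positive action, so the actions of loops parallel to the ends have a positive lower bound. Loops that sink into the neck or converge to constants have action tending to $0$. Hence breaking occurs only at nonconstant orbits. For the same reason, every Floer component of the limit lies in the cone, apart from finitely many punctures where it tends to the vertex. We discard the holomorphic buildings attached at these punctures.

Near a puncture with monodromy $g$, a component lifts to $\sum_j\xi_j(\zeta)\zeta^{\theta_j}f_j$, where $f_j$ is an eigenbasis of $g$ and the $\xi_j$ are holomorphic. As in Lemma 2.1, these frames extend the pulled-back tangent bundle over the puncture. They lower its degree by $\operatorname{age}(g)$ relative to the flat trivialization. The position of the puncture adds two real parameters. So each puncture lowers the expected dimension by $2(\operatorname{age}(g)-1)$.

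Every component meets the shell, so these punctured moduli spaces are regular for generic data [FHS]. Summing their dimensions gives
$$\Delta\ \ge\ \#\{\text{breakings}\}+\sum_{\text{punctures}}2(\operatorname{age}(g)-1).$$
If there are no punctures, the sequence stays away from the vertex. This proves the first two claims. If $\Delta=0$, the limit is an unbroken regular solution in the cone. The implicit function theorem then gives the third claim. ∎

Let $F^d$ denote the span of the nonconstant generators of degree at least $d$. By Lemma 3.1, differentials send $F^d$ into $F^{d+1}$, and $P$ and continuation maps respect the filtrations.

Write $\operatorname{gr}A_+$ and $\operatorname{gr}B_+$ for the complexes in which only the degree-one part of the differential is kept. They are computed in the cone. So they split by free homotopy classes of loops, that is, by conjugacy classes $[g]$.

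The next two lemmas recast computations of [GZ, Z2] (see also [MR]) in the form we need.

**Lemma 3.2.** *Suppose $2nT>D$. The cohomology of the $[g]$-summand of $\operatorname{gr}A_+$ is spanned by one odd class of degree $2\operatorname{age}(g)+1$, called the* low class, *and by even classes of degree at least $2nT$. In degrees below $D$, restriction identifies the cohomology of $\operatorname{gr}B_+$ with the span of the low classes for $H^{(\ell)}$.*

*Proof.* Consider the Floer complex of $H^0+\kappa|z|^2$ on $\mathbb C^n$, for paths with $x(1)=gx(0)$. By the dimension count above, rigid trajectories between nonconstant generators miss the origin. The centralizer of $g$ acts freely on these generators, and its order is invertible in $k$. The $[g]$-summand is the invariant part of the subcomplex they span.

The only other generator is the origin. It is even, of degree $2\operatorname{age}(g)$. The centralizer acts trivially on its orientation line, because it acts through the connected centralizer of $g$ in $U(n)$.

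The whole complex has the cohomology of the Hamiltonian $T\pi|z|^2$. That Hamiltonian has a single twisted orbit, which is even and has degree
$$2\sum_j\big(\theta_j+\#\{m\in\mathbb Z_{\ge0}:\theta_j+m<T\}\big)\ge2nT.$$
The long exact sequence gives the first statement. For the second, filter by the Morse index on $S^M$. The second page is $H^*(S^M)\otimes H(\operatorname{gr}CF(H^{(\ell)})_+)$, and $M>D$. ∎

**Lemma 3.3.** *$V$ is concentrated in even degrees. For large $T$, the map $\delta:V\to H^{\rm odd}(A_+)$ is an isomorphism. A nonzero $\delta x$ has a representative in $F^{2a_0+1}$, and none in $F^d$ with $d>2n+1$.*

*Proof.* We first show that $SH^*(W;k)=0$. Before choosing $\varepsilon$, subtract from $H^0$ a $C^2$-small bump function supported in a ball in $\{\frac12<|z|<1\}/G$. Choose it so that its only critical point of positive value is a nondegenerate maximum $x_0$.

Then $x_0$ has the largest action among constant orbits, so $dx_0\in A_+$. It represents the generator of $V^{2n}$. Indeed, shrinking the bump does not change its class, and for a very small bump the constant orbits form a Morse complex.

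The action of $x_0$ is bounded away from zero, so the proof of Lemma 3.1 applies to trajectories starting at $x_0$. In $\mathbb C^n$, the connecting map sends each of the $|G|$ lifts of $x_0$ to the same nonzero low class for $g=1$. So the leading term of $dx_0$ is a nonzero multiple of that class. All even classes of $\operatorname{gr}A_+$ have higher degree, so $\delta[x_0]\ne0$.

Dually, some class in $H^*(W;k)$ with nonzero $H^0$-component dies under the unital ring map to $SH^*(W;k)$. Such a class is a unit. So $SH^*(W;k)=0$, and $\delta$ is injective for large $T$.

Now remove the bump. The map $\delta$ factors through the corresponding map for any larger slope $T'$, by a filtered continuation map. For large $T'$, the even classes of slope $T'$ have filtration above every generator of slope $T$, so they map to zero. Hence $V$ is even.

By (Za) and Lemma 3.2, $\dim V=|\operatorname{Conj}G|\ge\dim H^{\rm odd}(A_+)$. So $\delta$ is an isomorphism. The last statement holds because the odd cohomology of $\operatorname{gr}A_+$ lies in degrees between $2a_0+1$ and $2n+1$. ∎

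Fix such a slope $T$.

### 3.3 The product on constants

Write $H_\Gamma$ for group hypercohomology, completed with respect to the degree in the standard periodic resolution. Call the filtration by that degree the *Borel filtration*. Let $\Lambda=H_\Gamma(k)$, and let $u\in\Lambda^2$ be the polynomial generator. Then $H_\Gamma(B_0)=V\otimes\Lambda/\Lambda^{>M}$.

For $x\in V^j$, choose a representing cocycle $a\in A_0^j$. Let $\operatorname{St}x\in V\otimes\Lambda^{\le M}$ be the class of $P(a^{\otimes\ell})$.

**Lemma 3.4.** *There are constants $c_j\in k^\times$ such that*
$$\operatorname{St}x\equiv c_j\,u^{j(\ell-1)/2}\,x\pmod{V^{>j}\otimes\Lambda}.$$

*Proof.* This is the local computation of [S, ShZ] at a Morse critical point. Changing the small Hamiltonian term changes $A_0^{\otimes\ell}\to B_0$ by an equivariant chain homotopy. So we may take that term much smaller than the gaps between the critical values of $\kappa f$.

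Inputs of degree $j$ then have outputs of degree at least $j$ in $A_0$. Outputs of degree $j$ arise only from perturbations of zero-energy solutions. These are the constant maps at the critical points of degree $j$.

At such a constant map, the linearized operator is injective by the energy identity, and it has index $j-\ell j$. Its invariant part is the corresponding operator on the cylinder, which is invertible. So the cokernel is a representation of $\Gamma$ of dimension $j(\ell-1)$ with no nonzero invariant vector.

The perturbed solutions are the zeros of an equivariant section of this cokernel bundle over $S^M$. Their count is its Euler class. This equals $c_ju^{j(\ell-1)/2}$, where $c_j$ is, up to sign, a product of nonzero weights. The local model, and hence $c_j$, depends only on $j$. Finally, each coefficient of $a$ equals its $\ell$-th power in $\mathbb F_\ell$. ∎

## 4. Proof of Theorem C

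Let $\delta_\Gamma:V\otimes\Lambda\to H_\Gamma(B_0)\to H_\Gamma(B_+)$ be the equivariant connecting map. It is linear over $k[u]$.

**Lemma 4.1.** *Let $x\in V$ be homogeneous, and let $y\in A_+$ be any odd cocycle representing $\delta x$. Then $u^{(\ell-1)/2}\,\delta_\Gamma(\operatorname{St}x)$ is a scalar multiple of $[P(y^{\otimes\ell})]$.*

*Proof.* Lift the chosen Morse cocycle to an even element $a\in A$ with $da=y$. Let $K$ be the abstract complex $a\mapsto y$ in degrees $0$ and $1$. Let $I\subset K^{\otimes\ell}$ be spanned by the tensors that contain a factor $y$.

We have $P(I)\subset B_+$. So $\delta_\Gamma(\operatorname{St}x)$ is the image of the connecting class $\partial[a^{\otimes\ell}]\in H^1_\Gamma(I)$.

The quotient $I/\langle y^{\otimes\ell}\rangle$ consists of free $k[\Gamma]$-modules in degrees $1,\dots,\ell-1$. Its hypercohomology therefore vanishes in degree $\ell$. So $u^{(\ell-1)/2}\partial[a^{\otimes\ell}]$ is a multiple of $[y^{\otimes\ell}]$. ∎

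### 4.1 Vanishing of $H^2$

**Lemma 4.2.** *Let $d$ be an integer with $2n+2\le d<D$, and let $\xi\in V\otimes\Lambda$. If $\delta_\Gamma\xi$ comes from $H_\Gamma(F^dB_+)$, then $\xi\in V\otimes\Lambda^{\ge d-2n-2}$.*

*Proof.* Choose Morse cocycles representing $V$ and tensor them with the unit cocycle of $S^M$. This embeds $V$ in $B_0$, with trivial action. Let $B'\subset B$ be its preimage, and put $Q_r=B'/F^rB_+$. Write $\delta':V\to H(B_+)$ for the non-equivariant connecting map.

Restrict to $CF(H^{(\ell)})$ and apply Lemma 3.3. This shows that, for $x\neq0$, the class $\delta'x$ has no representative of filtration above $2n+1$. Also $\dim V$ equals the number of low classes. So every low class of $\operatorname{gr}B_+$ is the leading term of a cocycle representing some $\delta'x$.

We claim that $Q_{r+1}\to Q_r$ is zero on ordinary cohomology for $2n+2\le r<D$. A cocycle of $Q_{r+1}$ has zero $V$-component, by the previous paragraph. So it is represented by $b\in B_+$ with $db\in F^{r+1}$.

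If the leading term of $b$ has degree below $r$, it is a cocycle of $\operatorname{gr}B_+$. By Lemma 3.2 it is a coboundary plus low classes. So we can remove it by subtracting a coboundary of $B'$. After finitely many such steps $b\in F^r$. This proves the claim.

An equivariant chain map that is zero on ordinary cohomology raises the Borel filtration on $H_\Gamma$ by at least one. Indeed, it sends the leading term of a cocycle to a coboundary. The hypothesis on $\xi$ implies that $\xi$ lifts to $H_\Gamma(Q_d)$. Push the lift through $Q_d\to\dots\to Q_{2n+2}\to V$ to obtain the result. ∎

Suppose $0\ne x\in V^2$. Represent $\delta x$ by $y\in F^{2a_0+1}$. By Lemma 3.1, $P(y^{\otimes\ell})$ lies in $F^dB_+$, where $d=\lfloor\ell(2a_0+1)\rfloor$. Lemmas 4.1 and 4.2 then give
$$u^{(\ell-1)/2}\operatorname{St}x\in V\otimes\Lambda^{\ge d-2n-2}.$$
By Lemma 3.4, this element has a nonzero component in $V\otimes\Lambda^{3(\ell-1)}$. But $\ell(a_0-1)>n$ implies $d-2n-2>3(\ell-1)$, a contradiction.

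So $V^2=0$. Since $Y$ is a rational homology sphere, $H^2(W;\mathbb Q)=0$.

### 4.2 Rationality of $G$

Now $c_1(W)$ is torsion, so a power of the flat trivialization extends over $W$. All our complexes are therefore graded by degree, and $\Delta$ is the true dimension. In particular $A_+=\operatorname{gr}A_+$ and $B_+=\operatorname{gr}B_+$.

Since $V$ is even and $\delta$ has degree one, Lemmas 3.2 and 3.3 show that all ages are integers. So $a_0\ge2$. By Lemma 3.1, all zero- and one-dimensional moduli spaces with nonconstant asymptotics lie in the cone.

Choose a basis $x_g\in V^{2\operatorname{age}(g)}$, indexed by conjugacy classes, such that $\delta x_g$ is the low class of the $[g]$-summand. The continuation map $CF(H^{(\ell)})\to A$ is the identity on $V$ and preserves the summands. So this basis has the same property for $H^{(\ell)}$, and hence for $B$.

By Lemma 3.2, in degrees below $D$ the equivariant cohomology of the $[g]$-summand of $B_+$ agrees with a free $\Lambda$-module on one generator $e_g$. This generator has degree $2\operatorname{age}(g)+1$. After rescaling it, degree considerations give
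$$\delta_\Gamma x_g=e_g+\sum_{\operatorname{age}(h)<\operatorname{age}(g)}\lambda_{gh}\,u^{\operatorname{age}(g)-\operatorname{age}(h)}e_h .\tag{4.1}$$
Lemma 3.4 gives a formula that is triangular in the opposite direction:
$$\operatorname{St}x_g=c\,u^{(\ell-1)\operatorname{age}(g)}x_g+\sum_{\operatorname{age}(h)>\operatorname{age}(g)}\mu_{gh}\,u^{\ell\operatorname{age}(g)-\operatorname{age}(h)}x_h,\qquad c\ne0 .\tag{4.2}$$

**Lemma 4.3.** *The class $u^{(\ell-1)/2}\,\delta_\Gamma(\operatorname{St}x_g)$ lies in $\Lambda\, e_{g^\ell}$.*

*Proof.* Represent $\delta x_g$ by a homogeneous cocycle $y$ in the $[g]$-summand. By Lemma 4.1, it suffices to treat $[P(y^{\otimes\ell})]$.

A map from $S$ to the cone determines a conjugacy class $\beta$ of homomorphisms $\pi_1S\to G$. This class is unchanged by deformation and by gluing on cylinders. So on $A_+^{\otimes\ell}$ we have $P=\sum_\beta P_\beta$. Each $P_\beta$ is a chain map, and $\Gamma$ permutes these maps.

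Suppose $\beta$ is not fixed by $\Gamma$. The cocycle $P_\beta(y^{\otimes\ell})$ has degree $\ell(2\operatorname{age}(g)+1)$, which lies strictly between $2n+1$ and $D$. By Lemma 3.2 it equals $db$ for some $b\in B_+$. The orbit of $\beta$ therefore contributes $d\sum_{\gamma\in\Gamma}\gamma b$, which is zero in $H_\Gamma(B_+)$.

Suppose $\beta$ is fixed. Base $\pi_1S$ at the fixed point $0$. It is free on $\ell$ loops around the inputs. The group $\Gamma$ permutes these loops cyclically, and their product is the output loop.

The cardinality of $\beta$ divides $|G|$, so it is prime to $\ell$. Hence $\beta$ contains a $\Gamma$-invariant homomorphism, which takes the same value on all $\ell$ loops. If $\beta$ contributes, that value is conjugate to $g$. So the output lies in the $[g^\ell]$-summand. ∎

We now prove two statements by downward induction on $\operatorname{age}(g)$: that $[g^\ell]=[g]$, and that $\delta_\Gamma x_g=e_g$.

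Apply $u^{(\ell-1)/2}\delta_\Gamma$ to (4.2). The result has degree below $D$. By the inductive hypothesis, the sum in (4.2) contributes only generators $e_h$ of larger age. So the component of age at most $\operatorname{age}(g)$ is $c$ times a power of $u$ times the right side of (4.1).

In particular, the coefficient of $e_g$ is nonzero. By Lemma 4.3, only $e_{g^\ell}$ can appear. Hence $[g^\ell]=[g]$, and all the $\lambda_{gh}$ vanish. This completes the induction.

So every $g\in G$ is conjugate to $g^\ell$, for all sufficiently large primes $\ell$. By Dirichlet's theorem these primes represent every unit modulo $|G|$. Therefore $G$ is rational. ∎

## 5. Proof of Theorem A

**Lemma 5.1.** *A nontrivial rational group $G\subset U(n)$ that acts freely on the sphere is $\mathbb Z/2$ or $Q_8$.*

*Proof.* The only possible involution in $G$ is $-1$, so the $2$-subgroups of $G$ are cyclic or generalized quaternion. There is no element $g$ of order $8$. Otherwise a Sylow $2$-subgroup of the normalizer of $\langle g\rangle$ would surject onto $(\mathbb Z/8)^\times$. But in a cyclic or generalized quaternion group, $g$ is conjugate at most to $g^{\pm1}$.

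Let $O$ be the largest normal subgroup of odd order. By the classification of fixed-point-free groups [Wo, Theorems 6.1.11 and 6.3.1], $G/O$ is one of the following:

* a cyclic or generalized quaternion $2$-group;
* $SL_2(\mathbb F_3)$ or $SL_2(\mathbb F_5)$;
* a group containing one of the last two with index two.

Quotients of rational groups are rational. The groups $\mathbb Z/4$, $SL_2(\mathbb F_3)$ and $SL_2(\mathbb F_5)$ are not rational, as their elements of order $4$, $3$ and $5$ respectively show. Since there is no element of order $8$, the quotient $G/O$ is $1$, $\mathbb Z/2$ or $Q_8$.

In the first two cases, $G$ is $O$ or $O\times\{\pm1\}$. Then $O$ is rational of odd order, hence trivial.

In the last case, suppose $O\ne1$. The four-group $Q_8/\{\pm1\}$ acts on $O$, so $O$ is generated by the centralizers of its involutions [Go, Theorem 6.2.4]. Hence some $t$ of order $4$ commutes with some $g\in O\setminus\{1\}$.

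By rationality, some $s$ conjugates $gt$ to $g^{-1}t$. This $s$ centralizes $t$ and inverts $g$. Replacing $s$ by an odd power, we may assume that it is a $2$-element. Then $\langle s,t\rangle$ is an abelian subgroup of a copy of $Q_8$, so it equals $\langle t\rangle$. Thus $s$ commutes with $g$, a contradiction. ∎

Suppose $W$ is a Liouville filling of $Y$, where $G\ne1$ and $\mathbb C^n/G$ is terminal. By Theorem C, $c_1(W)$ is torsion and $G$ is rational. By Lemma 5.1, $G$ is $\mathbb Z/2$ or $Q_8$. This contradicts Theorem B.

Finally, let $W$ be a symplectically aspherical strong filling. By (Zb), $\pi_1W$ is finite. So $\pi_2W$ spans $H_2(W;\mathbb R)$, and $\omega$ is exact. Since $H^1(Y;\mathbb R)=0$, a primitive can be chosen to agree with the given Liouville form near $Y$. So $W$ is a Liouville filling, which we have just excluded. ∎
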